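\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}{Theorem}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Hd}{\dot H^1}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\one}{{\mathbf 1}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[The energy-critical NLS in dimension three]{On scattering below the ground state for the focusing energy-critical Schr\"odinger equation in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the focusing quintic Schr\"odinger equation in $\R^3$. We prove that every solution whose energy and initial kinetic energy are smaller than those of the ground state is global and scatters. No symmetry and no finiteness of the mass are assumed. This settles the conjecture of Kenig and Merle in the only dimension in which it was open. The proof has two ingredients. The first is variational: the ground state energy is the least energy on the virial constraint associated with the dilations in any single direction, so that below this level the whole virial tensor is positive definite. The second is an almost monotone vector field, built from the harmonic extension of the density, which follows the solution in space and in scale. Together they exclude the critical element by means of the local conservation of mass and momentum alone.
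\end{abstract}

\maketitle

\section{Introduction}

The focusing energy-critical Schr\"odinger equation is a basic model for the competition between dispersion and self-attraction. In three space dimensions it reads
\begin{equation}\label{eq:nls}
i\partial_t u+\Delta u+|u|^4u=0,\qquad u(0)=u_0\in \Hd:=\dot H^1(\R^3,\mathbb C).
\end{equation}
Setting
$$A(u):=\int_{\R^3}|\nabla u|^2dx,\qquad B(u):=\int_{\R^3}|u|^6dx,$$
the conserved energy is $E(u):=\frac12A(u)-\frac16B(u)$. Both the equation and the energy are invariant under the scaling $u\mapsto\lambda^{1/2}u(\lambda^2t,\lambda x)$.

Equation \eqref{eq:nls} has the stationary solution $W(x)=(1+|x|^2/3)^{-1/2}$, called the ground state. By the results of Aubin and Talenti \cite{Au,Ta} it is an optimizer of the Sobolev inequality
\begin{equation}\label{eq:sob}
B(u)\le S^{-2}A(u)^3,\qquad S:=A(W)=B(W)=3E(W).
\end{equation}
Since $W$ does not disperse, large solutions need not scatter. Kenig and Merle \cite{KM} conjectured that $W$ is the first obstruction, namely that in every dimension $N\geq3$ the solutions of the energy-critical equation scatter as soon as
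\begin{equation}\label{eq:below}
E(u_0)<E(W)\quad\mbox{and}\quad A(u_0)<A(W).
\end{equation}
They proved this for radial data when $N=3,4,5$. For general data it was proved by Killip and Visan \cite{KV} when $N\ge5$ and by Dodson \cite{D4} when $N=4$. The case $N=3$ has remained open; see \cite{CH} for a recent partial reduction. The corresponding defocusing problem in $\R^3$ was solved by Bourgain \cite{Bo} for radial data and by Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT} in general, see also \cite{KV3}.

Our main result is the following.

\begin{thm}\label{thm:main}
Let $u_0\in\Hd$ satisfy \eqref{eq:below}. Then the solution $u$ of \eqref{eq:nls} is global, it belongs to $L^{10}(\R\times\R^3)$, and there exist $u_\pm\in\Hd$ such that
$$\lim_{t\to\pm\infty}\|u(t)-e^{it\Delta}u_\pm\|_{\Hd}=0.$$
\end{thm}

It is shown in \cite{KM} that, if Theorem \ref{thm:main} fails, then there is a counterexample of the following special type.

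\begin{definition}\label{def:compact}
A solution $u$ with maximal forward time of existence $T_+\in(0,\infty]$ has the \emph{compactness property} if there exist $x(t)\in\R^3$ and $\lambda(t)>0$ such that
$$K:=\left\{\lambda(t)^{1/2}u\big(t,x(t)+\lambda(t)\,\cdot\,\big)\ :\ t\in[0,T_+)\right\}$$
is relatively compact in $\Hd$.
\end{definition}

For radial solutions $x(t)=0$, and a truncated virial identity rules out such a counterexample. In general the difficulty is that the center $x(t)$ moves. When $N\ge5$ one shows that the solution has finite mass, and this controls $x(t)$. When $N=4$ the divergence of the mass is only logarithmic, and an interaction Morawetz estimate can still be used. When $N=3$ the mass of $W$ itself in a ball grows like the radius, and neither argument applies.

Our first ingredient resembles the variational approach of Bellazzini and Jeanjean \cite{BJ} to dipolar condensates. They explore the energy along mass preserving dilations, including anisotropic ones. They identify the ground state level with the least energy on the zero set of the virial functional, and deduce that below this level the functional keeps its sign along the flow. We consider the dilations in one direction only. For a unit vector $\nu\in\R^3$ we define
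$$A_\nu(u):=\int_{\R^3}|\nu\cdot\nabla u|^2dx,\qquad A_\nu^\perp(u):=A(u)-A_\nu(u),\qquad Q_\nu(u):=A_\nu(u)-\frac13B(u).$$
If $\nu=(1,0,0)$ and $u^s(x)=s^{1/2}u(sx_1,x_2,x_3)$, then $E(u^s)=\frac{s^2}{2}Q_\nu(u)+\frac12A_\nu^\perp(u)$. Thus $Q_\nu$ is the virial functional of this dilation, and the associated constraint is
$$V_\nu:=\{u\in\Hd\setminus\{0\}\ :\ Q_\nu(u)=0\}.$$

\begin{lem}\label{lem:var}
Let $\nu$ be a unit vector.
\begin{enumerate}
\item[(i)] For every $u\in\Hd$,
$$\frac13B(u)\le\left(\frac{A_\nu^\perp(u)}{2E(W)}\right)^2A_\nu(u).$$
\item[(ii)] $E(W)=\min_{u\in V_\nu}E(u)$.
\item[(iii)] If $E(u)<E(W)$ and $A(u)<A(W)$, then $A_\nu^\perp(u)\le2E(u)$. In particular $Q_\nu(u)>0$ unless $u=0$.
\end{enumerate}
\end{lem}

The usual virial argument for a focusing equation requires a vector field whose gradient is close to a multiple of the identity where the solution concentrates. In view of Lemma \ref{lem:var}, any nonzero positive semidefinite matrix will do. This leaves enough freedom to build the field from the density $|u(t)|^2$ alone, without reference to $x(t)$. We obtain in this way the next estimate.

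\begin{thm}\label{thm:length}
Let $u\not\equiv0$ satisfy \eqref{eq:below} and have the compactness property. Then there exists $C_u>0$ such that, for every compact interval $J\subset[0,T_+)$,
$$|J|\le C_u\sup_{t\in J}\lambda(t)^2.$$
\end{thm}

A short argument on the local mass then gives the rigidity statement from which Theorem \ref{thm:main} follows.

\begin{thm}\label{thm:rigid}
The only solution of \eqref{eq:nls} which satisfies \eqref{eq:below} and has the compactness property is $u\equiv0$.
\end{thm}

\begin{remark}\label{rem:idea}
The vector field is obtained as follows. At each scale $r$ we take the gradient of the \emph{logarithm} of the local mass. Because of the logarithm, its time derivative is controlled by a maximal function of the velocity, whatever the size of the mass. An average of these gradients over many scales has, up to a small error, a symmetric Jacobian matrix $M$. The trace of $M$ is positive where the solution concentrates, but $M$ has no sign. We therefore insert in the average, at each scale, the part of $M$ produced by the larger scales. The symmetric gradient of the resulting field is $M^2\geq0$, up to a small error.
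\end{remark}

\begin{remark}\label{rem:credit}
Several features of the proof have antecedents. Potential well arguments go back to Payne and Sattinger \cite{PS}. That different scalings can lead to the same threshold is a theme of \cite{IMN}, and Pohozaev constraints for dilations of only some of the variables are used for traveling waves in \cite{Ma}. Multipliers depending on the density originate in the interaction Morawetz estimates, see \cite{CKSTT}, and \cite{PV} for directional versions. Logarithmic averaging in the scale, combined with a local Galilean transformation, is used for focusing equations in \cite{D2,D4,DM}. A multiplier depending nonlinearly on the one-dimensional marginals of the density was recently introduced by Yang \cite{Y}, see also \cite{LY}, to prove blow-up of finite mass solutions of energy-subcritical equations. The device which produces $M^2$ is modeled on Bony's paraproduct \cite{Bony}.
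\end{remark}

\begin{remark}
Lemma \ref{lem:var} is specific to $N=3$, where the energy-critical power is also the one-dimensional mass-critical power. It uses the first condition in \eqref{eq:below} in an essential way. In particular we do not prove the stronger statement, obtained in \cite{KV} for $N\geq5$, in which \eqref{eq:below} is replaced by $\sup_tA(u(t))<A(W)$.
\end{remark}

In Section \ref{sec:prelim} we recall the results of \cite{KM} that we need. Lemma \ref{lem:var} is proved in Section \ref{sec:var} and the vector field is constructed in Section \ref{sec:field}. The three theorems are proved in Sections \ref{sec:length} and \ref{sec:end}. The virial identity is justified in an Appendix.

Throughout the paper the constants denoted by $C$, and those implicit in $\lesssim$ and $O(\cdot)$, are absolute. We write $\nabla^2$ for the Hessian and $I$ for the identity matrix, and inequalities between symmetric matrices are understood in the sense of quadratic forms.

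\section{The Cauchy problem and the critical element}\label{sec:prelim}

We use the following standard facts, see \cite{CW} and \cite[Section 2]{KM}. Every $u_0\in\Hd$ generates a unique maximal strong solution $u\in C((T_-,T_+);\Hd)$, which belongs to $L^{10}(J\times\R^3)$ for each compact interval $J\subset(T_-,T_+)$ and has constant energy. If $u_{0,n}\to u_0$ in $\Hd$, then for large $n$ the corresponding solutions are defined on $J$, and they converge to $u$ in $C(J;\Hd)$. Regularity in $H^l$ is propagated. Finally, if $u\in L^{10}([0,T_+)\times\R^3)$, then $T_+=\infty$ and $u$ scatters as $t\to+\infty$, and similarly for negative times.

By \eqref{eq:sob}, $A(u)=S$ implies $E(u)\ge E(W)$. Hence \eqref{eq:below} is preserved by the flow, and for such solutions
\begin{equation}\label{eq:bounds}
A(u(t))<S,\qquad B(u(t))\le A(u(t)),\qquad E(u)\ge\tfrac13A(u(t)).
\end{equation}
The next result is proved in \cite{KM} without any symmetry assumption.

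\begin{prop}[{\cite[Propositions 4.1 and 4.2]{KM}}]\label{prop:KM}
Assume that some solution satisfying \eqref{eq:below} has infinite $L^{10}$ norm on $(T_-,T_+)\times\R^3$. Then there exists a solution $u\not\equiv0$ which satisfies \eqref{eq:below} and has the compactness property.
\end{prop}

With a function $u\in\Hd$ we associate its density, current and stress tensor
$$\rho:=|u|^2,\qquad j:=2\im(\bar u\nabla u),\qquad \Sigma(u):=4\re(\nabla u\otimes\nabla\bar u)-\frac43|u|^6I.$$
Solutions of \eqref{eq:nls} satisfy in the sense of distributions (see the Appendix)
\begin{equation}\label{eq:laws}
\partial_t\rho+\dive j=0,\qquad \partial_tj+\dive\Sigma(u)=\nabla\Delta\rho.
\end{equation}
We measure the mass near $x$ at the scale $r>0$ by
\begin{equation}\label{eq:m}
m(t,x,r):=\int_{\R^3}k\Big(\frac{x-y}{r}\Big)\rho(t,y)\,dy,\qquad k(z):=\frac1{(1+|z|^2)^2}.
\end{equation}
This quantity is nondecreasing in $r$, and it is positive if $u(t)\ne0$.

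\begin{lem}\label{lem:compact}
Let $u\not\equiv0$ satisfy \eqref{eq:below} and have the compactness property. Then:
\begin{enumerate}
\item $b:=\inf_{t\in[0,T_+)}B(u(t))>0$, and $\lambda$, $1/\lambda$ are bounded on compact subsets of $[0,T_+)$.
\item For every $\sigma>0$ there exist $L,c_1>0$ such that, for all $t\in[0,T_+)$,
$$\int_{|x-x(t)|\ge L\lambda(t)}\big(|\nabla u|^2+|u|^6\big)dx\le\sigma^6,\qquad \int_{|x-x(t)|\le L\lambda(t)}\rho\,dx\ge c_1\lambda(t)^2.$$
\item For every $\varepsilon>0$ there exists $\Lambda>0$ such that $m(t,x,r)\le\varepsilon r^2$ for all $t\in[0,T_+)$, $x\in\R^3$ and $r\ge\Lambda\lambda(t)$.
\item If $T_+<\infty$, then $\lambda(t)\to0$ as $t\to T_+$.
\end{enumerate}
\end{lem}

\begin{proof}
All the elements of the compact set $\overline K$ have energy $E(u)>0$. Thus $0\notin\overline K$ and $b>0$. If $t_n\to t<T_+$ and $\lambda(t_n)$ tends to $0$ or to $\infty$, then the corresponding elements of $K$ converge weakly to $0$, which is impossible. This proves (1).

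By compactness the first bound in (2) holds for $L$ large, and we may also assume that $\int_{|x|\le L}|g|^6\ge b/2$ for all $g\in\overline K$. Then $g\mapsto\int_{|x|\le L}|g|^2$ is continuous and positive on $\overline K$, which gives the second bound.

For (3), consider the seminorms $p_r(g):=r^{-1}\sup_x\big(\int k(\frac{x-y}{r})|g(y)|^2dy\big)^{1/2}$. They satisfy $p_r(g)\lesssim\|g\|_6$ and $p_r(g)\le r^{-1}\|g\|_2$. By density, $p_r\to0$ as $r\to\infty$ uniformly on compact subsets of $L^6$, and (3) follows by scaling.

Finally the forward time of existence is bounded from below on $\overline K$ by some $c>0$. By scaling $T_+-t\ge c\lambda(t)^2$, which proves (4).
\end{proof}

\section{Proof of Lemma \ref{lem:var}}\label{sec:var}

We may assume that $\nu=(1,0,0)$. Applying \eqref{eq:sob} to $u(sx_1,s^{-1/2}x_2,s^{-1/2}x_3)$ and minimizing in $s>0$ we find
$$B(u)\le S^{-2}\inf_{s>0}\big(s^2A_\nu(u)+s^{-1}A_\nu^\perp(u)\big)^3=\frac{27}{4S^2}A_\nu(u)A_\nu^\perp(u)^2.$$
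Since $2E(W)=2S/3$, this is (i). Setting $y:=3A_\nu^\perp(u)/(2S)$ we thus have
\begin{equation}\label{eq:y}
Q_\nu(u)\ge(1-y^2)A_\nu(u)\quad\mbox{and}\quad 2E(u)=A_\nu^\perp(u)+Q_\nu(u).
\end{equation}

If $u\in V_\nu$, then $A_\nu(u)=B(u)/3>0$. Hence $y\ge1$ and $E(u)=A_\nu^\perp(u)/2\ge E(W)$. Since $W$ is radial, $A_\nu(W)=S/3=B(W)/3$ and so $W\in V_\nu$. This proves (ii).

Now let $u$ be as in (iii) and suppose that $y\ge1$. From \eqref{eq:y} and $A_\nu(u)\le S-A_\nu^\perp(u)=S(1-\frac23y)$ we get
$$2E(u)\ge\frac23Sy-S\Big(1-\frac23y\Big)(y^2-1)=S\Big(1-y^2+\frac23y^3\Big).$$
The right hand side is nondecreasing for $y\ge1$ and equals $2E(W)$ at $y=1$. This contradicts $E(u)<E(W)$. Therefore $y<1$, and (iii) follows from \eqref{eq:y} and the fact that $A_\nu(u)>0$ when $u\ne0$. \qed

\section{Construction of the vector field}\label{sec:field}

In this section $u\not\equiv0$ is a solution satisfying \eqref{eq:below}, and we omit the variable $t$. We define $v:=j/\rho$ and $\omega:=\nabla\rho/\rho$ where $\rho>0$, and $v=\omega=0$ elsewhere. Then almost everywhere
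\begin{equation}\label{eq:vw}
j=\rho v,\qquad\nabla\rho=\rho\omega,\qquad\rho\big(|v|^2+|\omega|^2\big)\le4|\nabla u|^2.
\end{equation}
We shall use the centered maximal function of the Radon measure $\rho\,dx$,
$$\cM h(x):=\sup_{s>0}\frac{\int_{|y-x|\le s}|h|\rho\,dy}{\int_{|y-x|\le s}\rho\,dy},$$
with the convention $0/0=0$. As a consequence of the Besicovitch covering theorem,
\begin{equation}\label{eq:max}
\|\cM h\|_{L^2(\rho)}\lesssim\|h\|_{L^2(\rho)}
\end{equation}
with a constant independent of $\rho$, see \cite[Theorem 2.19]{Mat}. Since $k$ is radial and decreasing, the layer cake formula gives
\begin{equation}\label{eq:cake}
\int_{\R^3} k\Big(\frac{x-y}{r}\Big)|h(y)|\rho(y)\,dy\le m(x,r)\,\cM h(x).
\end{equation}

Let $\chi$ be a fixed smooth nonincreasing function with $\chi=1$ on $(-\infty,\frac12]$ and $\chi=0$ on $[1,\infty)$. The construction depends on parameters $\sigma\in(0,1)$, $\varepsilon>0$ and $0<r_0<R$, which do not depend on time. For $x\in\R^3$ and $r\in[r_0,R]$ we set
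$$f:=\log\Big(1+\frac{m}{\varepsilon r^2}\Big),\qquad\theta:=1-e^{-f}=\frac{m}{m+\varepsilon r^2},\qquad\xi:=-r\nabla f,\qquad\Gamma:=-r^2\nabla^2f,$$
where $\nabla$ acts on $x$. Next we define
$$\tau(x,r):=\sigma\int_r^R\theta(x,s)\frac{ds}{s},\qquad a:=\sigma\chi(\tau),\qquad M(x,r):=\int_r^Ra(x,s)\Gamma(x,s)\frac{ds}{s}.$$
The matrices $\Gamma$ and $M$ are symmetric, and we write $M_0(x):=M(x,r_0)$. Our vector field is
\begin{equation}\label{eq:X}
X(x):=2\int_{r_0}^Ra(x,r)\,M(x,r)\,\xi(x,r)\,dr.
\end{equation}
It is smooth in $x$ and of class $C^1$ in $t$, see the Appendix.

\begin{prop}\label{prop:field}
At each time the following properties hold.
\begin{enumerate}
\item $\|X\|_3\lesssim R^2/\varepsilon$, and at every point
$$|\nabla X|\lesssim1,\qquad\tfrac12\big(\nabla X+\nabla X^T\big)=M_0^2+O(\sigma),\qquad|\nabla^2X|\lesssim\cM\omega.$$
\item There is a matrix valued kernel $G(x,y)$ such that
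$$\partial_tX(x)=\int_{\R^3}G(x,y)j(y)\,dy+O\big(\sigma\cM v(x)\big)$$
and $\int_{\R^3}|G(x,y)||h(y)|\rho(y)\,dy\lesssim\cM h(x)$ for every $h\in L^2(\rho)$.
\item Let $x_0\in\R^3$, $r_*\in[r_0,R]$ and $U:=\{|x-x_0|\le\sigma r_*\}$. Assume that
\begin{equation}\label{eq:hyp}
m(x_0,R)\le\varepsilon R^2\quad\mbox{and}\quad\tau(x,r_*)\ge1\ \mbox{ for all }x\in U.
\end{equation}
Then, setting $m_*:=m(x_0,r_*)$, we have for all $x,y\in U$
\begin{gather}
|\nabla^2X(x)|\lesssim\frac1{r_*},\qquad|G(x,y)-G(x_0,x_0)|\lesssim\frac{\sigma}{m_*},\label{eq:const}\\
\tr M_0(x_0)\ge1-C\sigma,\label{eq:trace}\\
G(x_0,x_0)\ge-\frac{1}{m_*}\big(M_0(x_0)^2+C\sigma I\big).\label{eq:G0}
\end{gather}
\end{enumerate}
\end{prop}

\begin{proof}
We write $D:=r\partial_r$ and we denote by $\one$ the characteristic function of the set $\{\tau<1\}$. Outside this set $a$ and its derivatives vanish. Since $-D\tau=\sigma\theta$, we have for every $x$
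\begin{equation}\label{eq:budget}
\int_{r_0}^R\sigma\theta\,\one\,\frac{dr}{r}\le1.
\end{equation}
We divide the proof into five steps. Only derivatives of order at most four occur. \medskip

\noindent{\bf Step 1: }{\it Size and gradient of $X$.} \medskip

From $|\nabla^lk|\lesssim k$ we get $r^l|\nabla^lm|\lesssim m$. For $l\geq1$, the derivative $\nabla^lf$ is a sum of products of one or more factors $\nabla^im/(m+\varepsilon r^2)$, with total order $l$. Hence $r^l|\nabla^lf|+r^l|\nabla^l\theta|\lesssim\theta$, and in particular $|\xi|+|\Gamma|\lesssim\theta\leq1$. By \eqref{eq:budget} it follows that $|M|\lesssim1$. Since $\int_r^\infty s^{-l-1}ds\le r^{-l}$, we obtain successively, for $l=1,2$,
\begin{equation}\label{eq:slow}
r^l|\nabla^l\tau|\lesssim\sigma,\qquad r^l|\nabla^la|\lesssim\sigma^2\one,\qquad r^l|\nabla^lM|\lesssim\sigma,\qquad r^l|\nabla^l(aM)|\lesssim\sigma^2\one.
\end{equation}
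As $r\nabla\xi=\Gamma$, differentiating \eqref{eq:X} and using \eqref{eq:slow} and \eqref{eq:budget} gives
$$\nabla X=2\int_{r_0}^RaM\Gamma\,\frac{dr}{r}+O(\sigma).$$
Thus $|\nabla X|\lesssim1$. Moreover $M(x,R)=0$ and
\begin{equation}\label{eq:square}
-D(M^2)=a(M\Gamma+\Gamma M),
\end{equation}
so the symmetric part of $\nabla X$ is $M_0^2+O(\sigma)$. Finally $|X|\lesssim\int_{r_0}^Rm/(\varepsilon r^2)\,dr$, and $\|m(\cdot,r)\|_3\lesssim r^3\|\rho\|_3\lesssim r^3$ by Young's inequality and \eqref{eq:bounds}. Hence $\|X\|_3\lesssim R^2/\varepsilon$. \medskip

\noindent{\bf Step 2: }{\it Second derivatives of $X$.} \medskip

The bounds of Step 1 give $r^2|\nabla^2(aM\xi)|\lesssim\sigma\theta\one$. Under \eqref{eq:hyp} we have $\one=0$ for $x\in U$ and $r\le r_*$. The first estimate in \eqref{eq:const} then follows from \eqref{eq:budget}.

Now let $x$ be arbitrary and $\Omega:=\cM\omega(x)$. Letting one derivative fall on $\rho$ in \eqref{eq:m} and using \eqref{eq:cake}, we find $r^l|\nabla^{l+1}m|\lesssim m\Omega$ for $l\ge0$. In each product below we use this new bound on one factor and the bounds of Step 1 on the others. This gives first
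$$r^l|\nabla^{l+1}f|+r^l|\nabla^{l+1}\theta|\lesssim\theta\,\Omega.$$
Therefore $|\nabla\tau|+r|\nabla^2\tau|\lesssim\tau\Omega$ and $|\nabla a|+r|\nabla^2a|\lesssim\sigma\Omega\one$. By \eqref{eq:budget} we then get $|\nabla M|+r|\nabla^2M|\lesssim\Omega$. Altogether $r|\nabla^2(aM\xi)|\lesssim\sigma\theta\Omega\one$, and one more use of \eqref{eq:budget} yields $|\nabla^2X(x)|\lesssim\Omega$. Point (1) is proved. \medskip

\noindent{\bf Step 3: }{\it The time derivative.} \medskip

Let $z:=(x-y)/r$. By the first equation in \eqref{eq:laws}, if $g$ is $k$ or one of its derivatives, then
\begin{equation}\label{eq:dt}
r\,\partial_t\int_{\R^3}g(z)\rho(y)\,dy=-\int_{\R^3}(\nabla g)(z)\cdot j(y)\,dy.
\end{equation}
By \eqref{eq:cake} the right hand side is $O(m\cM v)$. Hence $r|\partial_t\theta|+r|\partial_t\Gamma|\lesssim\theta\cM v$. Arguing as for \eqref{eq:slow} we obtain
$$r|\partial_t\tau|+r|\partial_tM|\lesssim\sigma\cM v,\qquad r|\partial_t(aM)|\lesssim\sigma^2\one\,\cM v.$$
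In view of \eqref{eq:budget}, the term of $\partial_tX$ in which the derivative falls on $aM$ is $O(\sigma\cM v)$. For the other term, \eqref{eq:dt} and $\xi=-r\nabla m/(m+\varepsilon r^2)$ give
$$r\,\partial_t\xi=\frac{\theta}{m}\int_{\R^3}\big((\nabla^2k)(z)+\xi\otimes(\nabla k)(z)\big)j(y)\,dy.$$
The formula in (2) therefore holds with
\begin{equation}\label{eq:G}
G(x,y):=2\int_{r_0}^R\frac{a\theta}{m}\,M\big((\nabla^2k)(z)+\xi\otimes(\nabla k)(z)\big)\frac{dr}{r},
\end{equation}
where $a,\theta,m,M,\xi$ are evaluated at $(x,r)$. The integrand is $O(\sigma\theta\one\,k(z)/m)$, so the bound in (2) follows from \eqref{eq:cake} and \eqref{eq:budget}.

The gradient of this integrand with respect to $(x,y)$ is $O(\sigma\theta\one/(rm))$. Under \eqref{eq:hyp} and for $x\in U$, only the scales $r>r_*$ contribute. For these $m(x,r)\ge m(x,r_*)\gtrsim m_*$, because $|\nabla\log m(\cdot,r_*)|\lesssim1/r_*$. Thus $|\nabla_{x,y}G|\lesssim1/(r_*m_*)$ on $U\times U$, which gives the second estimate in \eqref{eq:const}. \medskip

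\noindent{\bf Step 4: }{\it Proof of \eqref{eq:trace}.} \medskip

The function $r^{-3}k(x/r)=r(r^2+|x|^2)^{-2}$ is a multiple of the Poisson kernel, so $r^{-3}m$ is harmonic in $(x,r)$. In terms of $\Theta:=m/(\varepsilon r^2)$ this reads
$$-r^2\Delta\Theta=(D^2-3D+2)\Theta.$$
Since $f=\log(1+\Theta)$ we deduce that
\begin{equation}\label{eq:tr}
\tr\Gamma=D^2f-3Df+2\theta+(Df)^2+|\xi|^2\ge D^2f-3Df+2\theta.
\end{equation}
We multiply \eqref{eq:tr} by $a$ and integrate in $r$ at the point $x_0$. There $a$ is nondecreasing in $r$, with $a(r_0)=0$ and $a(R)=\sigma$. Since $0\le Dm\le4m$ we have $|Df|\le2$. Also $f\ge0$, and $f(R)\le\log2$ by \eqref{eq:hyp}. Integrating by parts,
$$\Big|\int_{r_0}^Ra\,D^2f\,\frac{dr}{r}\Big|\le4\sigma,\qquad-\int_{r_0}^Ra\,Df\,\frac{dr}{r}=-\sigma f(R)+\int_{r_0}^Rf\,Da\,\frac{dr}{r}\ge-\sigma.$$
On the other hand, since $\tau(x_0,r_0)\ge1$,
$$2\int_{r_0}^Ra\theta\,\frac{dr}{r}=2\int_0^1\chi(s)\,ds\ge1.$$
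This proves \eqref{eq:trace}. \medskip

\noindent{\bf Step 5: }{\it Proof of \eqref{eq:G0}.} \medskip

Let $k_1(z):=-z\cdot\nabla k(z)=4|z|^2(1+|z|^2)^{-3}$, so that $Dm=\int k_1(z)\rho(y)\,dy$. A direct computation shows that $|\nabla^2k+4kI|\lesssim k_1$ and $|\nabla k|^2\lesssim kk_1$. Hence $|r^2\nabla^2m+4mI|\lesssim Dm$ and, by the Cauchy--Schwarz inequality, $|r\nabla m|^2\lesssim m\,Dm$. It follows that
$$\Gamma=-\frac{r^2\nabla^2m}{m+\varepsilon r^2}+\xi\otimes\xi=4\theta I+O\Big(\frac{Dm}{m}\Big).$$
Together with \eqref{eq:square} this gives $8a\theta M=-D(M^2)+O(\sigma Dm/m)$.

We now work at the point $x_0$, where $a=0$ for $r\le r_*$ and so $M(r_*)=M_0$. Since $\nabla k(0)=0$ and $\nabla^2k(0)=-4I$, formula \eqref{eq:G} becomes
$$G(x_0,x_0)=-\int_{r_*}^R\frac{8a\theta M}{m}\frac{dr}{r}=\int_{r_*}^R\frac{D(M^2)}{m}\frac{dr}{r}+O\Big(\sigma\int_{r_*}^R\frac{Dm}{m^2}\frac{dr}{r}\Big).$$
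In particular this matrix is symmetric. The error term is $O(\sigma/m_*)$, and an integration by parts gives
$$\int_{r_*}^R\frac{D(M^2)}{m}\frac{dr}{r}=-\frac{M_0^2}{m_*}+\int_{r_*}^RM^2\,\frac{Dm}{m^2}\frac{dr}{r}\ge-\frac{M_0^2}{m_*}.$$
This proves \eqref{eq:G0} and the proposition.
\end{proof}

\section{Proof of Theorem \ref{thm:length}}\label{sec:length}

Let $\sigma\in(0,\frac14]$ be a small number. It will be fixed in Step 3, depending only on $E(u)$ and on the constant $b$ of Lemma \ref{lem:compact}. \medskip

\noindent{\bf Step 1: }{\it Choice of the parameters.} \medskip

Let $L$ and $c_1$ be given by Lemma \ref{lem:compact} (2) and set
$$\varepsilon:=\frac{c_1\sigma^2e^{-4/\sigma}}{8L^2}.$$
Let $\Lambda\ge2Le^{2/\sigma}/\sigma$ be given by Lemma \ref{lem:compact} (3). These numbers do not depend on $J$. We define $X$ by \eqref{eq:X} with
$$r_0:=\frac{2L}{\sigma}\inf_J\lambda,\qquad R:=\Lambda\sup_J\lambda,$$
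and we consider
$$Z(t):=\int_{\R^3}X(t,x)\cdot j(t,x)\,dx.$$
Since $\|j\|_{3/2}\lesssim1$ by \eqref{eq:bounds}, Proposition \ref{prop:field} (1) gives
\begin{equation}\label{eq:Z}
|Z(t)|\lesssim\varepsilon^{-1}\Lambda^2\sup_J\lambda^2.
\end{equation}

Now fix $t\in J$ and set $x_0:=x(t)$ and $r_*:=2L\lambda(t)/\sigma$, so that $U=\{|x-x_0|\le2L\lambda(t)\}$. Let $\varphi$ be a smooth function supported in $U$, with $0\le\varphi\le1$, $\varphi=1$ on $\{|x-x_0|\le L\lambda(t)\}$ and $\|\nabla\varphi\|_3\lesssim1$. We put
$$\psi:=\varphi u(t),\qquad\mu:=\|\psi\|_2^2,\qquad P:=\int_{\R^3}\varphi^2j\,dx=2\im\int_{\R^3}\bar\psi\nabla\psi\,dx.$$
By Lemma \ref{lem:compact} (2) and H\"older's inequality,
\begin{equation}\label{eq:psi}
\|\nabla(u-\psi)\|_2\lesssim\sigma,\qquad\mu\ge c_1\lambda(t)^2,\qquad|P|^2\le\|\varphi^2j\|_1^2\lesssim\mu.
\end{equation}
If $x,y\in U$ and $r\ge r_*$, then $|x-y|\le2\sigma r$. Hence
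\begin{equation}\label{eq:mlow}
m(x,r)\ge(1-8\sigma^2)\mu\ge\tfrac12c_1\lambda(t)^2\qquad\mbox{for }x\in U,\ r\ge r_*.
\end{equation}
By the choice of $\varepsilon$, this implies $\theta(x,r)\ge\frac12$ for $x\in U$ and $r_*\le r\le e^{2/\sigma}r_*$. Since $r_0\le r_*$ and $e^{2/\sigma}r_*\le R$, we get $\tau(x,r_*)\ge1$ on $U$. Also $m(x_0,R)\le\varepsilon R^2$ by the choice of $\Lambda$. Thus \eqref{eq:hyp} holds. \medskip

\noindent{\bf Step 2: }{\it Setting $H:=M_0(x_0)^2$, we have}
\begin{equation}\label{eq:Zprime}
Z'(t)\ge H:\Big(\int_{\R^3}\Sigma(\psi)\,dx-\frac{P\otimes P}{\mu}\Big)-C\sigma.
\end{equation}

Here the colon denotes the scalar product of matrices. By Lemma \ref{lem:virial} in the Appendix,
$$Z'(t)=\int_{\R^3}\nabla X:\Sigma(u)\,dx+\int_{\R^3}\nabla\dive X\cdot\nabla\rho\,dx+\int_{\R^3}\partial_tX\cdot j\,dx=:I_1+I_2+I_3.$$

From \eqref{eq:psi} and \eqref{eq:sob} we have $\|\Sigma(u)-\Sigma(\psi)\|_1\lesssim\sigma$. The tensor $\Sigma(\psi)$ is symmetric and supported in $U$, where $\nabla X=\nabla X(x_0)+O(\sigma)$ by \eqref{eq:const}. Proposition \ref{prop:field} (1) thus gives
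$$I_1=H:\int_{\R^3}\Sigma(\psi)\,dx+O(\sigma).$$

To estimate $I_2$ we use \eqref{eq:const} in $U$, and the bound $|\nabla^2X|\lesssim\cM\omega$ outside $U$. Since $\|u\|_{L^2(U)}\lesssim\sigma r_*\|u\|_6$, we obtain from \eqref{eq:vw} and \eqref{eq:max}
$$|I_2|\lesssim r_*^{-1}\|u\|_{L^2(U)}\|\nabla u\|_2+\|\cM\omega\|_{L^2(\rho)}\|\nabla u\|_{L^2(\R^3\setminus U)}\lesssim\sigma.$$

For $I_3$ we introduce the bilinear form
$$\mathcal G(g,h):=\iint g(x)\cdot G(x,y)h(y)\,\rho(x)\rho(y)\,dx\,dy.$$
By Proposition \ref{prop:field} (2) and \eqref{eq:max}, it is bounded on $L^2(\rho)$ by an absolute constant, and $I_3=\mathcal G(v,v)+O(\sigma)$. Since $\|(1-\varphi^2)v\|_{L^2(\rho)}\lesssim\sigma$, we may replace $v$ by $\varphi^2v$ at the cost of another error $O(\sigma)$. Then \eqref{eq:const} gives
$$I_3=P\cdot G(x_0,x_0)P+O\Big(\frac{\sigma}{m_*}\|\varphi^2j\|_1^2\Big)+O(\sigma).$$
Using \eqref{eq:G0}, \eqref{eq:psi} and \eqref{eq:mlow} we conclude that $I_3\ge-\mu^{-1}P\cdot HP-C\sigma$. This proves \eqref{eq:Zprime}. \medskip

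\noindent{\bf Step 3: }{\it Conclusion.} \medskip

Let $\nu$ be a unit vector and consider the Galilean transform
$$\psi_\nu(x):=e^{-i(P\cdot\nu)(x\cdot\nu)/(2\mu)}\psi(x).$$
We have $B(\psi_\nu)=B(\psi)$, $A_\nu^\perp(\psi_\nu)=A_\nu^\perp(\psi)$ and $A_\nu(\psi_\nu)=A_\nu(\psi)-(P\cdot\nu)^2/(4\mu)$.Therefore
\begin{equation}\label{eq:tensor}
\nu\cdot\Big(\int_{\R^3}\Sigma(\psi)\,dx-\frac{P\otimes P}{\mu}\Big)\nu=4Q_\nu(\psi_\nu).
\end{equation}
Set $\kappa:=\frac12\big(1+E(u)/E(W)\big)<1$. By Lemma \ref{lem:var} (iii), applied to $u(t)$, and by \eqref{eq:psi}, we have for $\sigma$ small
$$A_\nu^\perp(\psi)\le2E(u)+C\sigma\le2\kappa E(W),\qquad B(\psi)\ge\frac b2.$$
Lemma \ref{lem:var} (i), applied to $\psi_\nu$, now gives
$$4Q_\nu(\psi_\nu)\ge\frac43(\kappa^{-2}-1)B(\psi)\ge\frac23(\kappa^{-2}-1)\,b=:\delta>0.$$
Thus the matrix in \eqref{eq:tensor} is at least $\delta I$. On the other hand $H\ge0$, and for $\sigma$ small \eqref{eq:trace} gives
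$$\tr H\ge\frac13\big(\tr M_0(x_0)\big)^2\ge\frac14.$$
Hence \eqref{eq:Zprime} yields $Z'(t)\ge\delta/4-C\sigma$. As $C$ is absolute, we can fix $\sigma$, in terms of $E(u)$ and $b$ only, such that $Z'(t)\ge\delta/8$ for all $t\in J$. Integrating over $J$ and using \eqref{eq:Z} we obtain the theorem. \qed

\section{Proofs of Theorems \ref{thm:rigid} and \ref{thm:main}}\label{sec:end}

\begin{proof}[Proof of Theorem \ref{thm:rigid}]
Assume by contradiction that $u\not\equiv0$. As in \cite{Bo,KM} we use the slow variation of the local mass. By \eqref{eq:dt} and the Cauchy--Schwarz inequality we have $|\partial_tm|\lesssim m^{1/2}/r$, and so
\begin{equation}\label{eq:mass}
\big|m(t,x,r)^{1/2}-m(0,x,r)^{1/2}\big|\lesssim\frac tr.
\end{equation}

{\it Case $T_+<\infty$.} By Lemma \ref{lem:compact} (3) and (4), for each fixed $r$ we have $m(t,0,r)\to0$ as $t\to T_+$. Then \eqref{eq:mass} gives $m(0,0,r)\lesssim T_+^2/r^2$ for all $r>0$. Since $m$ is nondecreasing in $r$, this forces $u_0=0$, a contradiction. \medskip

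{\it Case $T_+=\infty$.} Theorem \ref{thm:length}, applied to $J=[0,n]$, provides times $t_n\in[0,n]$ such that $\lambda_n:=\lambda(t_n)$ satisfies $n\le2C_u\lambda_n^2$. In particular $\lambda_n\to\infty$ and $t_n\le2C_u\lambda_n^2$. Let $L$ and $c_1$ be given by Lemma \ref{lem:compact} (2) with $\sigma=1$, and let $\ell\ge L$ be arbitrary. Since $k\geq\frac14$ on the unit ball,
$$m(t_n,x(t_n),\ell\lambda_n)\ge\frac14c_1\lambda_n^2.$$
On the other hand Lemma \ref{lem:compact} (3), at time $0$, shows that $m(0,x(t_n),\ell\lambda_n)=o(\lambda_n^2)$ as $n\to\infty$. Dividing \eqref{eq:mass} by $\lambda_n$ and letting $n\to\infty$, we get $\sqrt{c_1}\lesssim C_u/\ell$. This is absurd for $\ell$ large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Proposition \ref{prop:KM} and Theorem \ref{thm:rigid}, every solution satisfying \eqref{eq:below} belongs to $L^{10}((T_-,T_+)\times\R^3)$. By the local theory recalled in Section \ref{sec:prelim}, it is global and it scatters in both time directions.
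\end{proof}

\section{Appendix}

It remains to justify \eqref{eq:laws}, the regularity of $X$, and the identity used in Step 2 of Section \ref{sec:length}.

\begin{lem}\label{lem:virial}
Let $u$ be a solution of \eqref{eq:nls} on a compact interval $J$. Then \eqref{eq:laws} holds, the field \eqref{eq:X} belongs to $C^1(J;W^{l,3}(\R^3))$ for every $l$, and
$$\frac{d}{dt}\int_{\R^3}X\cdot j\,dx=\int_{\R^3}\big(\nabla X:\Sigma(u)+\nabla\dive X\cdot\nabla\rho+\partial_tX\cdot j\big)dx.$$
\end{lem}

\begin{proof}
For smooth solutions \eqref{eq:laws} is a direct computation, see for instance \cite[Section 2]{CKSTT}. The map $u\mapsto(\rho,j,\nabla\rho,\Sigma(u))$ is continuous from $\Hd$ to $L^3\times L^{3/2}\times L^{3/2}\times L^1$. Approximating the initial datum by Schwartz functions, we thus obtain \eqref{eq:laws} in general.

The space $W^{3,3}(\R^3)$ embeds in $W^{1,\infty}(\R^3)$, and test functions are dense in it. Hence $t\mapsto j(t)$ is of class $C^1$ with values in the dual of $W^{3,3}$, and
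$$\langle\partial_tj,Y\rangle=\int_{\R^3}\big(\nabla Y:\Sigma(u)+\nabla\dive Y\cdot\nabla\rho\big)dx,\qquad Y\in W^{3,3}(\R^3,\R^3).$$

All the derivatives of $k$ belong to $L^1\cap L^\infty$. By the first equation in \eqref{eq:laws} and Young's inequality, $m(\cdot,\cdot,r)\in C^1(J;W^{l,3})$ for every $l$, with continuous dependence on $r\in[r_0,R]$. For $l\ge2$ the space $W^{l,3}$ is an algebra, on which smooth functions vanishing at the origin act smoothly by composition. Since $m+\varepsilon r^2\ge\varepsilon r_0^2$, the same regularity holds successively for $f$, $\theta$, $\xi$, $\Gamma$, $\tau$, $a-\sigma$, $M$ and $X$. The identity now follows from the product rule.
\end{proof}

\end{document}
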